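\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}
\newcommand{\CO}{\mathcal O}\newcommand{\CA}{\mathcal A}\newcommand{\CB}{\mathcal B}\newcommand{\CC}{\mathcal C}
\newcommand{\CH}{\mathcal H}\newcommand{\CX}{\mathcal X}\newcommand{\CY}{\mathcal Y}\newcommand{\CM}{\mathcal M}
\newcommand{\CI}{\mathcal I}\newcommand{\CR}{\mathcal R}\newcommand{\CL}{\mathcal L}
\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}\newcommand{\fP}{\mathfrak P}\newcommand{\fD}{\mathfrak D}
\newcommand{\fR}{\mathfrak R}\newcommand{\fm}{\mathfrak m}\newcommand{\fa}{\mathfrak a}
\newcommand{\msl}{\mathscr L}\newcommand{\msi}{\mathscr I}\newcommand{\bU}{\mathbf U}\newcommand{\bM}{\mathbf M}
\newcommand{\ov}{\overline}\newcommand{\cyc}{\chi_{\mathrm{cyc}}}
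\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Mag}{Mag}\DeclareMathOperator{\diag}{diag}
\newtheorem{thm}{Theorem}[section]\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}

\begin{document}
\title[A $2$-adic limit law for the Gross family]{A $2$-adic limit law for the central $L$-values of the Gross family in all weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\phi$ be the Hecke character of the Gross curve attached to a prime $q\equiv7\bmod 8$. Kezuka and Li found the $2$-adic valuation of the central $L$-value of the quadratic twist $\phi_D$ for a set of discriminants $D$ of density zero. We treat all twists of root number $+1$, and all odd powers of $\phi$ at once. After removal of an explicit power of $2$, the central values are interpolated by the square of a power series $c_D\in\Z_2[[z]]$. We prove that, as $D$ varies, $c_D$ is distributed like the Pfaffian of a large random alternating matrix over $\Z_2[[z]]$. In particular, for more than $41\%$ of these $D$ the central value is non-zero in every weight. For $D$ in one residue class modulo $8$, we treat weight two only.
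\end{abstract}
\maketitle

\section{Introduction}

Fix a prime $q\equiv7\bmod8$. Put $K=\Q(\sqrt{-q})\subset\C$, write $2\CO_K=\fp\fp^*$, and let $H$ be the Hilbert class field of $K$. Let $A/H$ be the $\Q$-curve of Gross \cite{Gr}, with complex multiplication by $\CO_K$ and minimal discriminant $(-q^3)$. Write $\Omega_\infty\CO_K$ for the period lattice of a global minimal model. The Weil restriction $B$ of $A$ to $K$ has a Hecke character $\phi$ of conductor $\fq=(\sqrt{-q})$, whose values generate a CM field $T$. There is a prime $\fP\mid\fp$ of $T$ with $T_\fP=\Q_2$ \cite{BG}. We fix an embedding $\ov\Q\to\C_2$ inducing $\fP$, and normalise $\ord(2)=1$.

Each twist of $A$ by a rational number is $A^{(D)}$ for a fundamental discriminant $D$ prime to $q$, and the root number of $\phi_D=\phi\chi_D$ is the sign of $D$. Let $\fD$ be the set of positive such $D$, including $1$, and consider the algebraic numbers
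\[
\CL(D)=\sqrt D\,L(\ov\phi_D,1)/\Omega_\infty\qquad(D\in\fD).
\]
One has $L(A^{(D)}/H,1)\ne0$ if and only if $\CL(D)\ne0$. Rohrlich \cite{Ro} proved that $\CL(1)\neq0$. Let $\omega_K(D)$ be the number of primes of $K$ dividing $D$. Let $\fR\subset\fD$ consist of the products of primes which are $1\bmod4$ and inert in $K$. Coates and Li \cite{CL} for $q\equiv7\bmod16$, and Kezuka and Li \cite{KL} in general, showed that $\ord\CL(D)=\omega_K(D)-1$ for $D\in\fR$. This covers $\asymp X/\log^{3/4}X$ discriminants up to $X$.

Our results need some notation. Let $\omega^+(D)$ and $\omega^-(D)$ count the prime factors $p\equiv3\bmod4$ of $D$ which are respectively split and inert in $K$, and put
\[
m(D)=\omega_K(D)-1+2\max\Bigl(0,\Bigl\lfloor\frac{\omega^-(D)-\omega^+(D)}2\Bigr\rfloor\Bigr).
\]
In Section~\ref{S2} we define a Selmer group $\Sel(D)$. It is $\Sel_{\fP^\infty}(B^{(D)}/K)$ if the maximum is zero, and belongs to an isogenous lattice otherwise. For $k\ge1$, put
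\[
L_k(D)=D^{k-1/2}L(\ov\phi^{\,2k-1}\chi,k),
\]
where $\chi$ is the primitive character of $K(\sqrt{(-1)^{k-1}D})/K$. This is a central value in weight $2k$.

Two elements of $\fD$ lie in the same \emph{class} if their quotient is a square in $\Q_2$ and in $\Q_q$. There are sixteen classes. Call $D$ \emph{anomalous} if it is odd and $\phi_D(\fp^*)\equiv1\bmod4$, and \emph{regular} otherwise. The anomalous $D$ form one residue class modulo $8$, hence two of the sixteen classes.

\begin{thm}\label{main1}
For every $D\in\fD$ we have
\[
\ord\CL(D)=m(D)+\ord\#\Sel(D),
\]
where both sides may be infinite. If $D\in\fR$, then $\Sel(D)=0$. If $D$ is regular and $\Sel(D)=0$, then $L_k(D)\ne0$ for every $k\ge1$.
\end{thm}

For $\CO=\Z_2[[z]]$ or $\Z_2$, let $\mu_\CO$ be the limit, as $g\to\infty$, of the law of the determinant of a Haar random alternating $2g\times2g$ matrix over $\CO$. We check in Section~\ref{S6} that the limit exists. The following is our main result.

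\begin{thm}\label{main2}
Every class contains a discriminant $D_*$ with $\Sel(D_*)=0$. Fix a class and such a $D_*$.
\begin{enumerate}
\item Suppose that the class is regular. For each $D$ in it, there is $c_D\in\Z_2[[z]]$, unique up to sign, such that
\begin{equation}\label{interp}
\frac{2^{-m(D)}L_k(D)}{2^{-m(D_*)}L_k(D_*)}=c_D(2k-2)^2\qquad\text{for all }k\ge1.
\end{equation}
The series $c_D^2$ are equidistributed for $\mu_{\Z_2[[z]]}$. That is, for every open and closed $\mathcal U\subset\Z_2[[z]]$, the $D$ with $c_D^2\in\mathcal U$ have natural density $\mu_{\Z_2[[z]]}(\mathcal U)$ in the class.
\item In every class, the left side of \eqref{interp} for $k=1$ is a square in $\Z_2$, and is equidistributed for $\mu_{\Z_2}$.
\end{enumerate}
\end{thm}

Define numbers $\alpha_0=0.4194\ldots$, $\alpha_1=0.2796\ldots$, and so on, by
\[
\sum_{j\ge0}\alpha_jx^j=\prod_{i\ge1}\frac{1-2^{1-2i}}{1-2^{1-2i}x}.
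\]

\begin{cor}\label{cor}
\begin{enumerate}
\item The $D$ with $\ord\CL(D)=m(D)+2j$ have density $\alpha_j$ in $\fD$. The number of fundamental discriminants $1\le D<X$ with $L(A^{(D)}/H,1)\ne0$ is asymptotic to $\frac{3q}{\pi^2(q+1)}X$.
\item Among regular $D$, those for which $c_D$ has exactly $j$ zeros in the disc $|z|<1$ of $\C_2$, counted with multiplicity, have density $\alpha_j$. For a set of regular $D$ of density $\alpha_0$, we have $L_k(D)\ne0$ for all $k\ge1$ simultaneously.
\end{enumerate}
\end{cor}

We comment on the relation with earlier work. Theorem~\ref{main1} contains the valuation formula of \cite{KL}. Its first assertion is a form of the $\fP$-part of the Birch--Swinnerton-Dyer formula, which is known by Burungale--Flach \cite{BF} and Burungale--Tian \cite{BT1}. We reprove it because we need a finer identity. For $q=7$ and $D=1$, square roots of the values $L_k(D)$, and their non-vanishing for odd $k$, go back to Rodriguez Villegas and Zagier \cite{RVZ}. Sofer \cite{So} studied the $p$-adic interpolation of such square roots.

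Smith \cite{Sm1,Sm2,Sm3} determined the distribution of $2^\infty$-Selmer groups in many twist families. Combined with converse theorems \cite{BT1,BT2,OAI}, his work gives non-vanishing with density one for elliptic curves over $\Q$. For $q=7$, Corollary~\ref{cor}(1) can be deduced from these results and \cite{BF}, and we expect that \cite[Theorem~2.14]{Sm2} would serve for any $q$. A Selmer group, however, sees only the valuation of one $L$-value. The new point in Theorem~\ref{main2} is a limit law for a whole $2$-adic $L$-function. It gives the joint distribution of the central values in all weights, and the distribution of the zeros. Random alternating matrices were proposed as a model for Tate--Shafarevich groups in \cite{BKLPR}, in agreement with the heuristics of Delaunay \cite{De}. Random $p$-adic matrices were proposed as a model for $\lambda$-invariants by Ellenberg, Jain and Venkatesh \cite{EJV}.

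In the proof, the main conjecture expresses the $2$-adic $L$-function as a unit of a group ring times a determinant of Fox derivatives. Modulo $2^{j+1}$, the entries are sums of functions of at most $j+2$ prime factors of $D$. The terms of top degree are Milnor invariants, and we show that they are random enough to determine the law. The unit depends on fewer primes at a time, so it does no harm.

From Smith we take the use of product sets of twists, the choice of a favoured lattice, and the idea of randomising one $2$-adic digit at a time through a symbol of top degree. The use of Koch's presentation \cite{Ko} and Milnor invariants follows Morishita \cite{Mo} and \cite{HMM}. The congruences satisfied by an element of a group ring underlie Zhao's method \cite{Zh}, as used in \cite{KL}, and are also exploited in \cite{BT2,OAI}.

Section~\ref{S2} writes the Selmer group as an intersection of two Lagrangians. Section~\ref{S3} carries out the first descent for almost all $D$, and Section~\ref{S4} reduces the remaining descents to one alternating matrix. Section~\ref{S5} applies the main conjecture and proves Theorem~\ref{main1}. Theorem~\ref{main2} and Corollary~\ref{cor} are proved in Section~\ref{S6}.

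\section{Preliminaries}\label{S2}

Fix a class. Put $\CO=\Z_2[[\varpi]]$ if it is regular. Put $\CO=\Z_2$ and $\varpi=0$ if it is anomalous. The substitution $\varpi=(5^{z/2}-1)/2$ identifies $\Z_2[[\varpi]]$ with $\Z_2[[z]]$. Set $t=2\varpi$, so that $1+t=5^{k-1}$ at $z=2k-2$. We write $\fm$ for the maximal ideal of $\CO$. A bar over a module denotes reduction modulo $2$.

Let $\rho,\rho^*:G_K\to\Z_2^\times$ give the action on $B_{\fP^\infty}$ and on its complex conjugate, so that $\rho\rho^*=\cyc$. Then $\rho/\rho^*=\chi_{-4}5^\lambda$ for a homomorphism $\lambda:G_K\to\Z_2$, and $\lambda\bmod2$ cuts out $K(\sqrt2)$. For $D$ in the class, put $\psi=\rho\chi_D(1+t)^\lambda$ and $\psi^*=\cyc/\psi$. Let $U_1=U^+\oplus U^-=\CO^2$ be the $G_\Q$-module induced from $\psi$. Thus $G_K$ acts by $\diag(\psi,\psi^*)$, and complex conjugation exchanges the coordinates. Put $U_2=\{(x,x'):x\equiv x'\bmod2\}$.

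Let $(U,U')$ be either $(U_1,U_2)$ or $(U_2,2U_1)$. The determinant gives a perfect alternating pairing $\langle\,,\rangle:U\times U\to\CO(1)$. Both $U/U'$ and $U'/2U$ are $\ov\CO$ with trivial action. We fix $\epsilon\in U'$, independent of $\varpi$, which generates the latter. An inertia generator at $q$ has square $-1$ and determinant $1$ on $U$. Note that
\begin{equation}\label{const}
\diag\bigl((1+t)^\lambda,(1+t)^{-\lambda}\bigr)=1+2\diag(x,x'),\qquad x\equiv x'\equiv\lambda\varpi\bmod2.
\end{equation}
Hence the action on $\ov U$ depends on neither $\varpi$ nor $D$. It is the regular representation of $\Gal(E/\Q)=\{1,\sigma\}$, where $E=K$ for $U_1$ and $E=\Q(\sqrt q)$ for $U_2$. Let $E'$ be the other of these two fields. An odd prime $p\mid D$ has \emph{type} $1$, $2$, $3$ or $4$ according as it splits in both fields, in $E$ only, in $E'$ only, or in neither. Let $n_i$ count the primes of type $i$, and put $n=\sum n_i$.

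\medskip
Let $S$ be a finite set of primes not dividing $2q$, and put $\Sigma=\{\infty,2,q\}\cup S$, in this order and with $S$ increasing. Let $G$ be the Galois group of the maximal pro-$2$ extension of $\Q$ unramified outside $\Sigma$. Choose decomposition groups, the one at $2$ lying over $\fp$. For $v\in\Sigma$, the maximal pro-$2$ quotient of $G_{\Q_v}$ has a minimal presentation by a free pro-$2$ group $\Phi_v$ and one relation $r_v^0$, as follows.
\begin{itemize}
\item For odd $p$, $\Phi_p$ is generated by an inertia generator $x_p$ and a Frobenius $y_p$, and $r^0_p=y_px_py_p^{-1}x_p^{-p}$.
\item $\Phi_\infty$ is generated by complex conjugation $x_\infty$, and $r_\infty^0=x_\infty^2$.
\item $\Phi_2$ has three generators $x_2,y_2,y_2'$. We take $x_2$ non-trivial on $\sqrt2$, on $K_\infty$ and on $K_\infty^*$. Here $K_\infty$ and $K_\infty^*$ are the $\Z_2$-extensions of $K$ unramified outside $\fp$ and $\fp^*$ respectively.
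\end{itemize}
By Kummer theory, $H^1(\Q_v,\Z_2(1))$ surjects onto $H^1(\Q_v,\F_2)$. Nakayama's lemma then shows that
\begin{equation}\label{cross}
\text{every crossed homomorphism $\Phi_v\to\Z_2(1)$ vanishes at $r_v^0$.}
\end{equation}
Let $\Phi$ be the free pro-$2$ product of the $\Phi_v$, and $F$ its free factor generated by the $x_v$. The $x_v$ generate $G$ minimally, as one sees by listing the quadratic characters. Let $R$ be the kernel of $F\to G$. We need Koch's presentation with the reciprocity law in an exact form, analogous to a Heegaard splitting.

\begin{prop}\label{heeg}
There are powers $r_v=(r_v^0)^{a_v}$ with $a_v\in\Z_2^\times$, and a retraction $\theta:\Phi\to F$ compatible with the maps to $G$, such that the $\theta(r_v)$ generate $R$ as a normal subgroup and $\theta(\prod_vr_v)=1$.
\end{prop}

\begin{proof}
Start with any compatible retraction. The group $H^2(G,\F_2)$ is dual to $R/R^2[R,F]$, and the value of a class at $\theta(r_v^0)$ is its invariant at $v$. A class is determined by its invariants, and they have sum zero \cite[Ch.~11]{Ko}. So the $\theta(r_v^0)$ generate $R$ normally, and their product lies in $R^2[R,F]$.

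Put $R_1=R$, $R_{i+1}=R_i^2[R_i,F]$ and $\{g,\eta\}=g\eta g^{-1}\eta^{-\cyc(g)}$. Let $R_i^\dagger\subset R_{i+1}$ be the closed subgroup generated by the $\{g,\eta\}$ with $g\in F$ and $\eta\in R_i$. The group $R/R_1^\dagger$ is abelian and is spanned over $\Z_2$ by the $\theta(r_v^0)$. Also $R^2[R,F]=R^2R_1^\dagger$. Hence we can choose the $a_v$ so that $r=\prod r_v$ has $\theta(r)\in R_1^\dagger$. It now suffices to show that, if $\theta(r)\in R_i^\dagger$, then changing $\theta$ by elements of $R_i$ achieves $\theta(r)\in R_{i+1}^\dagger$.

Work modulo $R_{i+1}^\dagger$, and let $\eta\in R_i$. Then $R$ centralises $R_{i+1}$. Squaring $g\eta g^{-1}=\{g,\eta\}\eta^{\cyc(g)}$ gives $\{g,\eta\}^2=1$. It follows that $\{g,\eta\}$ is central, and is a homomorphism in $g$. Let $c:\Phi\to\Z_2(1)$ be a crossed homomorphism vanishing on the $x_v$, and define $\theta'(g)=\eta^{c(g)}\theta(g)$ on the generators. Then $\theta'(g)=e(g)\eta^{c(g)}\theta(g)$ for all $g\in\Phi$, where $e$ is trivial on the generators and
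\[
e(gg')=e(g)e(g')\{\theta g,\eta\}^{c(g')}.
\]
We have $c(r)=0$ by \eqref{cross}. The element $e(r)$ is the value at $r$ of the cup product of $\{\theta(\cdot),\eta\}$ with $c\bmod2$.

This cup product on $\Hom(\Phi,\F_2)$ is the sum of the Hilbert symbols. It is perfect, and $\Hom(G,\F_2)$ is isotropic of half the dimension. The characters vanishing on the $x_v$ form a complement, so they pair perfectly with $\Hom(G,\F_2)$. For any $g\in F$ we can therefore choose $c$ with $\theta'(r)=\{g,\eta\}\theta(r)$. Finitely many such steps make $\theta(r)$ trivial.
\end{proof}

Suppose that the odd primes of $D$ lie in $S$. Let $\Phi_D$ be the free product of the $\Phi_v$ with $v\mid2qD\infty$, and from now on let $r$ be the product of the corresponding $r_v$. Let $F_D$ be the quotient of $F$ by the other $x_p$. Then $\theta(r)=1$ in $F_D$.

A cocycle on a free group may be prescribed arbitrarily on the generators. Put $Z_v=Z^1(\Phi_v,U)$ and
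\[
\CH=\{f\in Z^1(\Phi_D,U):f(r)=0,\ f(x_q)=0\}.
\]
We have $f(r)=\sum f(r_v)$, and each $f(r_v)$ lies in $U'$. For odd $p$,
\begin{equation}\label{fox}
f(r_p^0)=(1-x_p^p)f(y_p)+(y_p-N_p)f(x_p),\qquad N_p=1+x_p+\dots+x_p^{p-1}.
\end{equation}
Since $1-x_q^{\pm1}$ maps $U$ bijectively onto $U'$, restriction identifies $\CH$ with $\bigoplus_{v\ne q}Z_v$.

Write $\CH=\CX\oplus\CY$, where $\CX$ carries the values at the $x_v$ and $\CY$ the other values. Split these further as $\CX_{\rm g}\oplus\CX_{\rm b}$ and $\CY_{\rm g}\oplus\CY_{\rm b}$. The first summands belong to the odd $p\mid D$, and the second to $2$ and $\infty$. Let $\CA\subset\CH$ consist of the cocycles pulled back from $F_D$ by $\theta$. It is the graph of a map $J(D):\CX\to\CY$, whose blocks are Fox derivatives.

Let $\tau(f)$ be the homomorphism $f\bmod U'$, with values in $\ov\CO$, and put $\tau_p(f)=\tau(f)(x_p)$. For $p$ of type $1$ or $2$, let $h_p\in\CY_{\rm g}$ have the value $\epsilon$ at $y_p$ and all other coordinates zero.

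For cocycles $f,f'$, let $[f,f']:\Phi_D\to\CO(1)$ be the continuous function which vanishes on the generators and satisfies
\[
[f,f'](gg')=[f,f'](g)+g[f,f'](g')+\langle f(g),gf'(g')\rangle.
\]
Define
\begin{equation}\label{b}
b(f,f')=[f,f'](r)=\sum_v[f,f'](r_v)+\sum_{v<v'}\langle f(r_v),f'(r_{v'})\rangle.
\end{equation}
By a \emph{Lagrangian} we mean an isotropic direct summand of half the rank.

\begin{lem}\label{quad}
On $\CH$ the form $b$ is symmetric, even and perfect, and $\CA$ is Lagrangian. For $f\in\CY_{\rm g}$ and $f'\in\CH$,
\begin{equation}\label{B1}
b(f,f')\equiv\sum_{p\mid D,\ p\ne2}\langle f(y_p),y_pf'(x_p)\rangle\bmod2.
\end{equation}
In particular $b(h_p,f')\equiv\tau_p(f')\bmod2$. Moreover $b(h_p,h_l)\equiv0\bmod4$.
\end{lem}

\begin{proof}
Write $\partial u$ for the coboundary of $u$. The functions $[f,f']-[f',f]-\langle f,f'\rangle$ and $g\mapsto[f,\partial u](g)-\langle f(g),gu\rangle$ are crossed homomorphisms. By \eqref{cross},
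\begin{equation}\label{cob}
b(f,f')-b(f',f)=\langle f(r),f'(r)\rangle,\qquad[f,\partial u](r_v)=\langle f(r_v),u\rangle.
\end{equation}
This gives the symmetry. The quadratic form $Q_0=x^2+xx'+x'^2$ on $\ov U$ is invariant, and $[f,f]-Q_0\circ f$ is a homomorphism modulo $2$. It vanishes at $r$, so $b$ is even on $\CH$.

Modulo $\fm$, the cocycles with values in $\F_2\epsilon$ are isotropic, and they pair with the quotient by the sum of the Hilbert symbols. So $b$ is perfect on $Z^1(\Phi_D,U)$. The cocycles $\partial u$ with $u\in\frac12U'$ form a direct summand $\mathcal T$, which evaluation at $x_q$ maps bijectively to $U$. By \eqref{cob}, its orthogonal on either side is $\{f:f(r)=0\}=\CH\oplus\mathcal T$. So $b$ is perfect on $\CH$. For $f,f'\in\CA$, the function $[f,f']$ factors through $\theta$ up to a crossed homomorphism, and so vanishes at $r$.

If $f\in\CY_{\rm g}$, then every $f(r_v)$ is divisible by $2$, by \eqref{fox} and $f(r)=0$. For $p=q$ or an odd $p\mid D$, evaluate $[f,f']$ on both sides of $y_px_p=r_p^0x_p^py_p$. This gives $[f,f'](r_p)\equiv\langle f(y_p),y_pf'(x_p)\rangle\bmod2$, and \eqref{B1} follows from \eqref{b}. Finally, apply \eqref{B1} to the lattice $U'$, whose form is $b/2$, to obtain the last assertion.
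\end{proof}

We turn to the local conditions, first for $U=U_1$. The values of $\psi^*-1$ on $\Phi_2$ generate an ideal $2^a\CO$, with $a=1$ for regular $D$. This is where regularity is needed. Let $f_0=2^{-a}\partial(0,1)\in Z_2$. Put $\CB_v=\{f\in Z_v:f(r_v)=0\}$ for $v\ne2$. Let $\CB_2$ consist of the $f$ with $f(r_2)=0$ whose $U^-$-component lies in $\CO f_0$. For $U_2$, intersect these modules with $Z^1(\Phi_v,U_2)$. In both cases put $\CB=\bigoplus_{v\ne q}\CB_v\subset\CH$.

Let $\xi_D$ be $\chi_D$ written additively, and let $D_0$ be the odd part of $D$.

\begin{lem}\label{local}
The module $\CB$ is Lagrangian, and each $\tau(\CB_v)$ is a direct summand of $\Hom(\Phi_v,\ov\CO)$. For odd $p\mid D$ we have the table
\[
\begin{array}{c|cccc}
\text{type}&1&2&3&4\\\hline
\tau(\CB_p)&(*)&\text{all}&0&\xi(x_p)=0\\
\{\xi:\xi\epsilon\in\ov\CB_p\}&(*)&0&\text{all}&\xi(x_p)=0
\end{array}
\]
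Here $(*)$ is the condition $\xi(y_p)=\bigl(e_p+\xi_D(y_p)+\lambda(y_p)\varpi\bigr)\xi(x_p)$, with $e_p\in\F_2$ independent of $D$. For $U=U_1$ we have $\tau(\CB_\infty)=0$, and $\tau(\CB_2)$ has rank $2$ or $3$ according as $D_0\equiv1$ or $3\bmod4$.
\end{lem}

\begin{proof}
By \eqref{fox}, $\CB_p$ consists of the pairs $(f(x_p),f(y_p))=(u,\frac12(1-y_p)u)$. Here $u$ runs over $U$ for types $1,2$, and over $U'$ for types $3,4$. The quotient $Z_p/\CB_p$ is $2U$ or $U'$ accordingly. The map $U'/2U\to U/U'$ induced by $\frac12(1-y_p)$ is zero if $p$ splits in $E'$, and bijective otherwise. Together with \eqref{const}, this gives the table.

Let $U=U_1$. Then $\CB_\infty=\CO(1,-1)$. By \eqref{cob}, $\CB_2=f_0^\perp\oplus\CO f_0$, where the orthogonal is taken in $Z^1(\Phi_2,U^+)$ for the pairing $[\,,](r_2)$. Hence $\tau(\CB_2)=\beta^\perp+\ov\CO\beta$, where $\beta=f_0\bmod2$ and the pairing is the Hilbert symbol. We have $\beta=\beta_0+\varpi\xi_8$, where $\beta_0$ is the non-trivial unramified character for odd $D$, and is $\xi_D$ plus an unramified character for even $D$. As $(2,2)_2=1$, the self-pairing of $\beta$ is the constant $(D,-1)_2$. This gives the rank.

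So for $U_1$ each $Z_v/\CB_v$ is free, and each $\tau(\CB_v)$ is a direct summand. The quotient $Z_v/\CB_v$ for $U_2$ is the kernel of a surjection from the one for $U_1$ onto a free $\ov\CO$-module. Both properties therefore pass to $U_2$. Finally $\CB$ is isotropic by \eqref{cob}, because $\CB_v[1/2]$ is spanned by coboundaries and, for $v=2$, cocycles with values in $U^+$.
\end{proof}

Let $M_U(D):\CA\to\CH/\CB$ be the natural map. Both sides are free of rank $2n+4$. Put
\begin{equation}\label{w}
w(U)=\sum_{v\ne q}\rk\tau(\CB_v)-n-2=n_2-n_3+\rk\tau(\CB_2)+\rk\tau(\CB_\infty)-2.
\end{equation}
On passing from $U$ to $U'$, the inclusion of the sources has determinant $2^{n+2}$, and that of the targets has determinant $2^{n+2-w(U)}$. Thus, up to a unit,
\begin{equation}\label{isog}
\det M_{U'}(D)=2^{w(U)}\det M_U(D),\qquad w(U_2)=-w(U_1)=2\Bigl\lfloor\frac{\omega^--\omega^+}2\Bigr\rfloor.
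\end{equation}
From now on $U$ is the \emph{favoured} lattice: $U_1$ if $w(U_1)\ge0$, and $U_2$ otherwise. We write $M(D)=M_U(D)$ and $w=w(U)$. Note that $w$ is even.

Define $\Sel(D)$ to be the kernel of $M(D)\otimes\Q_2/\Z_2$ at $\varpi=0$. A global class which is trivial at $q$ has a unique representative vanishing on $\Phi_q$. So, by Proposition~\ref{heeg}, $\Sel(D)$ is the Bloch--Kato Selmer group of $U\otimes\Q_2/\Z_2$ at $\varpi=0$. For $U_1$ it is $\Sel_{\fP^\infty}(B^{(D)}/K)$, by Shapiro's lemma.

\section{The first $2$-descent in the family}\label{S3}

\begin{lem}\label{inert}
If $D\in\fR$, then $\Sel(D)=0$.
\end{lem}

\begin{proof}
All primes of $D$ have type $4$, and $U=U_1$. Let $f$ lie in the reductions of both $\CA$ and $\CB$ modulo $\fm$. The quadratic character $\tau(f)$ is even, is unramified outside $2$, and is orthogonal at $2$ to the unramified character. So it is trivial, and $f=\xi\epsilon$. By Lemma~\ref{local} and its proof, $\xi$ is unramified at all primes. Hence $f=0$.
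\end{proof}

Fix an integer $N\ge1$ and let $X\to\infty$. Constants may depend on $q$ and $N$. Put $\ell=\log\log X$, and let $S$ consist of all $p\le X$ not dividing $2q$. Call $p$ \emph{large} if $p\ge e^{\ell^2}$. Cut the large primes into \emph{cells}, each consisting of the primes in one residue class modulo $8q$ and in one interval $[x,(1+\ell^{-2})x)$. A cell has $\gg x/(\ell^2\log x)$ elements. It is \emph{low} if $(\log X)^{0.1}\le\log p\le(\log X)^{0.2}$ on it, and \emph{high} if $(\log X)^{0.7}\le\log p\le(\log X)^{0.8}$ on it.

A \emph{box} is a set of discriminants $D\le X$ in our class of the following form. The $2$-part and the odd prime factors which are not large are fixed, and the large prime factors run independently over given distinct cells. We give a box the uniform measure. The lattice $U$, the types and $w$ are constant on it. We use $p$ both for a prime factor of $D$ and for its position among the factors, so that $\CH$ is one fixed free module throughout the box.

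By the Landau--Page theorem, at most one real primitive character of conductor at most $\exp((\log X)^{1/4})$ has a real zero exceeding $1-c(\log X)^{-1/4}$. If it exists, let $e_X$ be the part of its conductor prime to $2q$. Then $e_X\to\infty$.

All but $o(X)$ of the $D\le X$ in our class lie in boxes with the following properties, and we consider only such boxes.
\begin{itemize}
\item $n\le2\ell$, at most $\ell^{0.1}$ prime factors are not large, and $e_X$ does not divide their product.
\item $\ell^{1/3}\le n_2-n_3\le\ell^{2/3}$.
\item Each reduced residue class modulo $8q$ supplies $\gg\ell$ low cells and $\gg\ell$ high cells.
\end{itemize}
Indeed, $n_2-n_3=|\omega^+-\omega^-|$ once the right side exceeds $1$, and these properties follow from the Tur\'an--Kubilius inequality and the Erd\H os--Kac theorem. Only $O(X/\ell)$ integers have two prime factors in one interval or exceed $X(1+\ell^{-2})^{-2\ell}$.

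Let $\CI_1$ and $\CI_2$ be the positions of type $1$, congruent to $5$ modulo $8$, whose cells are respectively low and high. A \emph{character} now means a homomorphism $\xi:F_D\to\F_2$ with $\xi(x_q)=0$, specified by its coordinates $\xi(x_v)$. Put
\[
V_p(\xi)=\xi(y_p)+\bigl(e_p+\xi_D(y_p)\bigr)\xi(x_p),
\]
with $e_p=0$ unless $p$ has type $1$. A \emph{chain} is a sequence of characters $\xi^{0}\ne0,\xi^1,\dots,\xi^m$, with $m<N$, unramified at the primes of types $3$ and $4$, and satisfying the following at all $p$ of types $1$ and $3$:
\[
V_p(\xi^i)=\xi^{i-1}(x_p)\ \text{ if }p\equiv5\bmod8,\qquad V_p(\xi^i)=0\ \text{ otherwise}.
\]
Here $\xi^{-1}=0$. These equations say that $\sum\xi^i\varpi^i$ lies in $\tau(\CB_p)$ modulo $\varpi^{m+1}$. Call $D$ \emph{generic} if the following hold.
\begin{enumerate}
\item[(G1)] No character $\xi\ne0$ unramified at types $2,4$ has $V_p(\xi)=0$ at all $p$ of types $1,2$.
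\item[(G2)] For every chain, $p\mapsto\xi^m(x_p)$ is non-constant on each of $\CI_1$ and $\CI_2$.
\end{enumerate}

\begin{prop}\label{generic}
Uniformly in the box, $D$ is generic with probability $1-o(1)$.
\end{prop}

\begin{proof}
Call a character \emph{small} if it is unramified at the large primes. Let $\xi\neq0$ be small. If its conductor divides $8$, it is non-trivial at all primes which are $5\bmod8$, or at all primes which are $3\bmod4$. Otherwise the prime number theorem in progressions shows that the independent events $\xi(y_p)=0$, for $p\in\CI_2$, each have probability at most $2/3$. There are $O(2^{\ell^{0.1}})$ small characters. So we may assume that none of them violates (G1) or begins a chain.

Let $\zeta_v$ be the basis of $\Hom(F,\F_2)$ dual to the $x_v$. Let $\Omega$ be the list of the $e_p$ and $\zeta_v(y_p)$, for $p$ large and $v$ not large. It takes $2^{O(\ell^{1.1})}$ values. For large $p\ne l$ put $Z_{pl}=\zeta_l(y_p)$, and put $Z_{pp}=\sum_{l\ne p}Z_{pl}$. Up to a constant, $Z_{pl}$ is the Legendre symbol of $l$ and $p$. Up to a function of $\Omega$, we have $V_p(\xi)=\sum_lZ_{pl}\xi(x_l)$.

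We use the estimate $\sum\alpha_p\beta_l(\frac lp)\ll xx'\min(x,x')^{-1/32}$, valid for $p\asymp x$, $l\asymp x'$ and bounded coefficients \cite[Lemma~4]{HB}. It shows that every non-trivial additive character of $(Z_{pl})_{p<l}$, multiplied by the indicator of a value of $\Omega$, has mean $O(e^{-\ell^2/40})$. The union bounds below involve $2^{O(\ell^{1.1})}$ events, each given by a value of $\Omega$ and linear conditions. So we may treat the $Z_{pl}$ with $p<l$ as uniform and independent of $\Omega$.

There is a large prime of type $4$. Hence, on the large primes of the other types, $Z$ is a constant plus a uniform symmetric matrix. Suppose that $m+1$ characters are unramified at type $4$ and independent modulo small characters. Then they take prescribed values $V_p$ at $g$ large primes of the other types with probability at most $2^{m^2-(m+1)g}$. In particular (G1) fails with probability at most $2^{n_3-n_2+2+\ell^{0.1}}+o(1)=o(1)$.

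Let $\CI$ be $\CI_1$ or $\CI_2$. Let $\Xi\subset\F_2^\CI$ be spanned by the constants and the vectors $(\xi(y_p))_p$ with $\xi$ small. It is determined by $\Omega$. If (G2) fails for $\CI$, take a shortest chain for which the vectors $(\xi^i(x_p))_{p\in\CI}$ are dependent modulo $\Xi$.

This chain is independent modulo small characters. For $m=0$ we have assumed so. For $m\ge1$, a relation would read $\xi^m=\sum_{i<m}c_i\xi^i+\xi$ with $\xi$ small. Applying $V_p$ for $p\in\CI$ would give $\xi^{m-1}\equiv\sum_{i<m} c_i\xi^{i-1}\bmod\Xi$, contrary to minimality.

Given $\Omega$, there are at most $2^{(m+1)(n_1+n_2)-\#\CI+O(\ell^{0.1})}$ candidates for such a chain. Each occurs with probability at most $2^{-(m+1)(n_1+n_3)+O(\ell^{0.1})}$. The total is $o(1)$, because $\#\CI\gg\ell$ and $n_2-n_3\le\ell^{2/3}$.
\end{proof}

\section{Descent to an alternating matrix}\label{S4}

Let $D$ be generic. Let $Y\subset\ov\CH$ be spanned by the $h_p$. It is isotropic of rank $n_1+n_2$. Put $\CR=\ov\CA\cap(\ov\CB+Y)$ and $W=\tau(\CR)$.

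\begin{lem}\label{W}
The module $W$ is a direct summand of rank $w$ of $\Hom(F_D,\ov\CO)$, and its formation commutes with reduction modulo $\varpi$.
\end{lem}

\begin{proof}
Modulo $\fm$ we have $\CB\cap Y=0$. We also have
\begin{equation}\label{strict}
\CA\cap\CB\cap Y^\perp=0\qquad\text{modulo }\fm.
\end{equation}
Indeed, an element of this intersection has $\tau=0$ by (G2), and then vanishes by (G1). By duality $\ov\CA+\ov\CB+Y=\ov\CH$. So $\CR$ is free of rank $n_1+n_2$, and its formation commutes with reduction.

By Lemma~\ref{local}, the kernel of $\tau$ on $\CR$ consists of the $\xi\epsilon$ for which $\xi$ is unramified at $q$ and at types $2,4$, and satisfies $\rk\tau(\CB_2)+\rk\tau(\CB_\infty)$ conditions at $2$ and $\infty$. These conditions are independent modulo $\fm$. This is because $-1$, $2$, a prime of $\CI_1$ and a prime of type $3$ generate $\Q_2^\times\times\mathbb R^\times$ modulo squares. By \eqref{w}, $\tau$ has rank $w$ on $\CR$, both over $\ov\CO$ and modulo $\fm$. The lemma follows.
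\end{proof}

By (G2), there is a set $P\subset\CI_1$ of $w$ positions such that the coordinates at $P$ map $W$ bijectively to $\ov\CO^P$. Take the lexicographically first such set. Choose $g_p\in\CB$ with $b(g_p,h_l)=\delta_{pl}$ for $p,l\in P$, and put
\[
\tilde h_p=h_p-\tfrac12\sum_{l\in P}b(h_p,h_l)g_l,\qquad
\CB_0=\CB\cap\langle h_p:p\in P\rangle^\perp,\qquad
\CC=\CB_0\oplus\langle\tilde h_p:p\in P\rangle.
\]
Then $\CC$ is Lagrangian, and $\tilde h_p\equiv h_p\bmod2$ by Lemma~\ref{quad}.

We claim that $\CH=\CA\oplus\CC$. Work modulo $\fm$, and let $f=g+h\in\CA$, with $g\in\CB_0$ and $h\in\langle h_p:p\in P\rangle$. Then $f\in\CR$, and $f$ is orthogonal to the $h_p$ with $p\in P$. So $\tau(f)=0$, and $f\in Y^\perp$. For $f'=g'+h'\in\CR$, with $g'\in\CB$ and $h'\in Y$, we get $0=b(f,f')=b(f,g')=b(h,f')$. By the choice of $P$ this forces $h=0$. Then $f=0$ by \eqref{strict}, which proves the claim.

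Let $\pi$ be the projection onto $\CA$ along $\CC$. For $h\in Y$, the element $\pi h$ lies in $\CR$ and is orthogonal to the $h_p$ with $p\in P$. Hence
\begin{equation}\label{piY}
\tau(\pi Y)=0.
\end{equation}
Put $f_p=\pi g_p$ and
\[
\CM(D)=\bigl(b(f_p,g_l)\bigr)_{p,l\in P}.
\]
The $\tau(f_p)$ form the basis of $W$ dual to $P$. Since $\CA$ and $\CC$ are isotropic,
\begin{equation}\label{proj}
b(\pi f,f')+b(f,\pi f')=b(f,f').
\end{equation}
So $\CM(D)$ is alternating.

We compute $\det M(D)$ using the basis of $\CA$ coming from $\CX$, and bases of the $Z_v/\CB_v$ to be chosen in Section~\ref{S5}. The isomorphism $\CB\to\CC$ which fixes $\CB_0$ and sends $g_p$ to $\tilde h_p$ gives, by duality, a basis of $\CH/\CC$. The $f_p$ are orthogonal to $\CB_0$ and dual to the $\tilde h_p$. Therefore
\begin{equation}\label{fact}
\det M(D)=\nu(D)\det\CM(D),\qquad\nu(D)=\det(\CA\to\CH/\CC)\in\CO^\times.
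\end{equation}
Neither factor depends on the choice of the $g_p$.

For $l$ of type $1$, put $s_l=(\tau_l(f_p))_{p\in P}\in(\ov\CO/\varpi^N)^P$.

\begin{lem}\label{span}
The matrices $(s_l+s_{l'})\wedge s_{p}$, with $l,l'\in\CI_1$ and $p\in\CI_2$, span over $\F_2$ all alternating $w\times w$ matrices over $\ov\CO/\varpi^N$.
\end{lem}

\begin{proof}
It suffices to show that no non-zero $\F_2$-linear form is constant on the $s_l$ with $l\in\CI_1$, or on those with $l\in\CI_2$. In the regular case such a form sends $s_l$ to the coefficient of $\varpi^{N-1}$ in $\xi(x_l)$, for some $\xi\in W\smallsetminus\varpi^NW$. Write $\xi=\varpi^{N-1-m}\sum_i\xi^i\varpi^i$ with $\xi^0\ne0$. By Lemma~\ref{W}, the sum lies in $W$. So $\xi^0,\dots,\xi^m$ is a chain, and (G2) applies. In the anomalous case, use (G2) with $m=0$.
\end{proof}

\begin{prop}\label{vary}
Let $0\le j<N$, and let $D,D'$ be generic in one box. Read all congruences modulo $\varpi^{2N}$ as well. Suppose that $b$, $\CB$ and the basis of $\CH/\CB$ agree for $D$ and $D'$ modulo $2^{N+3}$. Suppose that $\delta=J(D')-J(D)$ satisfies
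\[
\delta f\equiv2^j\sum_{p,l}\gamma_{pl}\tau_l(f)h_p\bmod2^{j+1},
\]
for an alternating matrix $\gamma$ over $\F_2$ indexed by the positions of type $1$. Suppose also that the block $\CX_{\rm b}\to\CY_{\rm b}$ of $\delta$ vanishes modulo $2^{j+2}$. Then $D$ and $D'$ have the same set $P$, and
\[
\CM(D')\equiv\CM(D)+2^j\sum_{p<l}\gamma_{pl}\,s_p\wedge s_l\bmod(2^{j+1},\varpi^N).
\]
Moreover $\nu(D')\equiv\nu(D)$ modulo $2$, and modulo $2^{j+2}$ if $j\ge1$.
\end{prop}

\begin{proof}
Modulo $\fm$, the spaces $\CA+Y$ and $\CB$ are the same for $D$ and $D'$, and they determine $W$. So $P$ is the same. We may therefore work over $\CO/(2^{N+2},\varpi^{2N})$, with one quadratic form $Q(f)=\frac12b(f,f)$ and one $\CC$. View $\delta$ as a map $\CA\to\CY$, so that $\CA'=(1+\delta)\CA$.

Write $f_p'=f+\delta f$ with $f\in\CA$. Then $f+\pi\delta f=f_p$. By \eqref{piY} we have $\tau(f)=\tau(f_p)$, so $\delta f\equiv\delta f_p\bmod2^{j+1}$. As $f_p'-f_p\in\CC$,
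\[
b(f_p'-f_p,g_l)=b(f_p'-f_p,f_l)=b(\delta f,f_l)\equiv b(\delta f_p,f_l)\bmod2^{j+1}.
\]
By Lemma~\ref{quad}, this is the formula for $\CM(D')$.

Next, $\nu(D')/\nu(D)=\det(1+\pi\delta)$. Modulo $2$, the map $2^{-j}\pi\delta$ factors as $\ov\CA\to Y\to\ov\CA$, and the composite in the other order is zero by \eqref{piY}. So its characteristic polynomial is a power of the variable. This gives the congruence modulo $2$. For $j\ge1$ it also gives $\det(1+\pi\delta)\equiv1+\tr(\pi\delta)\bmod2^{2j+1}$, and here $2j+1\ge j+2$.

Let $j\geq1$. Choose a basis $(u_i)$ of $\CY$ consisting of a basis of $\CY_{\rm g}$ which contains all the $h_p$, and a basis of $\CY_{\rm b}$. Let $(u_i^*)$ be the dual basis of $\CA$. Put $d_{ii'}=b(\delta u_i^*,u_{i'}^*)$, so that $\delta u_i^*=\sum d_{ii'}u_{i'}$. Since $\CA'$ is isotropic,
\[
d_{ii'}+d_{i'i}=-b(\delta u_i^*,\delta u_{i'}^*),\qquad d_{ii}=-Q(\delta u_i^*).
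\]
Both vanish modulo $2^{2j+1}$, because $Q$ vanishes on $Y$. By \eqref{proj},
\[
\tr(\pi\delta)=\sum_{i,i'}d_{ii'}b(u_i,\pi u_{i'})\equiv\sum_{i<i'}d_{ii'}\bigl(2b(u_i,\pi u_{i'})-b(u_i,u_{i'})\bigr)\bmod2^{j+2}.
\]
We show that each term on the right vanishes modulo $2^{j+2}$.
\begin{itemize}
\item Suppose that $u_i$ and $u_{i'}$ are both among the $h_p$. Then $2^j\mid d_{ii'}$, and the bracket is divisible by $4$ by \eqref{piY} and Lemma~\ref{quad}.
\item Suppose otherwise that one of them lies in $\CY_{\rm g}$. Then $2^{j+1}\mid d_{ii'}$, and the bracket is even by \eqref{B1}.
\item Suppose that both lie in $\CY_{\rm b}$. By \eqref{B1}, the $\CX_{\rm g}$-component of $u_i^*$ is even. The hypotheses on $\delta$ then give $2^{j+2}\mid d_{ii'}$.\qedhere
\end{itemize}
\end{proof}

\section{A main conjecture for the family of twists}\label{S5}

Let $\msi$ be the ring of integers of the completed maximal unramified extension of $\Q_2$. We use the following known results.

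\smallskip\noindent
(A) \emph{The Katz measure} \cite[II.4.12, II.4.14]{dS}. For $\mathfrak f\ne1$ prime to $\fp$, there is an $\msi$-valued measure $\mu(\mathfrak f)$ on the ray class group of conductor $\mathfrak f\fp^\infty$. Adding a new prime $v$ to $\mathfrak f$ multiplies it by $1-\mathrm{Frob}_v^{-1}$. In the limit one obtains $\mu(\mathfrak f\fp^{*\infty})$. Let $\varepsilon$ have type $(k,1-k)$, with $k\geq1$, and conductor dividing $\mathfrak f2^\infty$. Its integral, divided by $\Omega_\fp^{2k-1}$, is
\[
\Omega_\infty^{1-2k}\Bigl(\frac{2\pi}{\sqrt q}\Bigr)^{k-1}(k-1)!\,G(\varepsilon)\Bigl(1-\frac{\varepsilon(\fp)}2\Bigr)L_{\mathfrak f\fp^*}(\varepsilon^{-1},0).
\]
Here $\Omega_\fp\in\msi^\times$, and $G(\varepsilon)\neq0$ is a Gauss sum depending only on the component of $\varepsilon$ at $\fp$.

\smallskip\noindent
(B) \emph{The main conjecture} \cite[Theorems~1.1 and 1.2]{Mu}. Let $L_\infty/K_\infty$ be finite, with $L_\infty/K$ abelian. Let $X(L_\infty)$ be the Galois group of its maximal abelian pro-$2$ extension unramified outside $\fp$. Let $\chi$ be a character of $\Gal(L_\infty/K_\infty)$ whose conductor has prime-to-$\fp$ part $\mathfrak f\ne1$. After inverting $2$, the $\chi$-branch of $\mu(\mathfrak f)$ generates the characteristic ideal of the $\chi$-part of $X(L_\infty)$.

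\smallskip\noindent
(C) \emph{Vanishing of $\mu$-invariants} \cite{OV,CKL}; see also \cite[\S5]{KL}. The module $X(K_\infty)$ is finitely generated over $\Z_2$, and the image of $\mu(\fq)$ on $\Gal(K_\infty/K)$ is non-zero modulo $2$.

\smallskip\noindent
(D) \emph{Waldspurger's theorem} (\cite[Corollaire~2]{W1} and the main theorem of \cite{W2}), for the newform of weight $2k$ and level $q^2$ attached to $\ov\phi^{\,2k-1}$. If $D,D_*$ lie in one class and $L_k(D_*)\ne0$, then $L_k(D)/L_k(D_*)$ is a square in $T$.

\smallskip
Write $D=d\prod_{p\mid D_0}p^*$, where $p^*=\pm p\equiv1\bmod4$. The factor $d$ is fixed by the class. Put $\Gamma=\Gal(K_\infty/K)$, $\Gamma^*=\Gal(K_\infty^*/K)$ and $\Delta=\Gal(\Q(\sqrt{p^*}:p\in S)/\Q)$. Let $\Lambda=\Z_2[[\Gamma\times\Gamma^*]][\Delta]$, with tautological characters $\kappa$ of $\Gamma\times\Gamma^*$ and $\chi_\Delta$ of $\Delta$. Let $\bU=\bU^+\oplus\bU^-$ be the module induced from $\rho\kappa$, twisted by $\chi_d\chi_\Delta$. Then $G_K$ acts on $\bU^+$ by $\Psi=\rho\kappa\chi_d\chi_\Delta$. Let $\msl\in\Lambda\hat\otimes\msi$ be the integral of $\Psi$ against $\mu(\fq\fp^{*\infty}\prod_{p\in S}p)$.

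We evaluate cocycles of $F$ on $\Phi$ through $\theta$. Define
\begin{gather*}
\bM:Z^1(F,\bU)\oplus\bU^-\longrightarrow\bU^S\oplus\bU^{x_\infty=1}\oplus\bU^+\oplus Z^1(\Phi_2,\bU^-),\\
(f,u)\longmapsto\bigl((f(r_p))_{p\in S},\ f(r_\infty),\ f^+(r_2),\ f^-|_{\Phi_2}-\partial u\bigr).
\end{gather*}
Its restriction $\bM_v$ to $\{f(x_v)=0\}$ is a square matrix. As $\bM$ kills the pairs $(\partial u,u^-)$ and $\det(x_q-1)=2$, we have
\[
\Theta:=\tfrac12\det\bM_q=\pm\det\bM_2/\det(x_2-1).
\]
The next proof passes from characters to the group ring by means of (C), a device familiar from \cite{BuG}.

\begin{prop}\label{MC}
There is a unit $\mathbf u$ of $\Lambda\hat\otimes\msi$ such that, with determinants taken on $\bU$,
\[
\msl\prod_{p\in S}\det(y_p-N_p)=\mathbf u\,\Theta\prod_{p\in S}\det(y_p-1).
\]
\end{prop}

\begin{proof}
Replace $\Gamma^*$ by a finite quotient. We shall see that neither side is a zero divisor. So $\mathbf u$ is unique, and we may then pass to the limit. The ring is now Cohen--Macaulay, so it suffices to compare the two sides at each prime $\fa$ of $\Lambda$ of height one.

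If $2\in\fa$, let $\mathcal W$ be the residue field of $\fa$, which is the fraction field of $\F_2[[\Gamma]]$, and let $v=2$. Otherwise $\Lambda_\fa$ is a discrete valuation ring; let $\mathcal W=\mathrm{Frac}(\Lambda_\fa)/\Lambda_\fa$ and $v=q$. In both cases $x_v-1$ is bijective on $\bU\otimes\mathcal W$.

If $(f,u)$ lies in the kernel of $\bM_v\otimes\mathcal W$, then $f$ kills all the relations, by Proposition~\ref{heeg}. So $f$ is a cocycle of $G$. Every class has a unique representative with $f(x_v)=0$. By Shapiro's lemma, the kernel is an extension of
\[
\ker\bigl(H^1(G_{K,\Sigma},\mathcal W(\Psi))\to H^1(K_{\fp^*},\mathcal W(\Psi))\bigr)
\]
by $H^0(K_{\fp^*},\mathcal W(\Psi))$.

Let $L_\infty$ be the field cut out by $\mathcal W(\Psi)$. No finite prime of $K$ splits completely in $K_\infty$. So inflation and restriction identify the displayed group with the equivariant homomorphisms $X_\Sigma\to\mathcal W(\Psi)$. Here $X_\Sigma$ is defined like $X(L_\infty)$, with ramification allowed also above $q$ and $S$. By class field theory and Brumer's theorem \cite{Br}, the kernel of $X_\Sigma\to X(L_\infty)$ is the direct sum of the tame inertia groups $\Z_2(1)$ at the finitely many primes above $q$ and $S$.

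Suppose that $2\in\fa$. Then $L_\infty=K_\infty$, and $X_\Sigma/2$ is finite by (C). So $\bM_2\otimes\mathcal W$ is injective, and $\Theta$ is a unit at $\fa$. The remaining determinants are units too, and so is $\msl$, by (A) and (C).

Suppose that $2\notin\fa$. The valuation of $\Theta$ is the length of the kernel of $\bM_q\otimes\mathcal W$. By (B), it is the valuation of the product of the following: the primitive $2$-adic $L$-function; the factor $1-\Psi(\mathrm{Frob}_{\fp^*})^{-1}$, if $\Psi$ is unramified at $\fp^*$; and $\det(y_p-p)$ for each $p\in S$ at which $\Psi$ is unramified. By (A), the valuation of $\msl$ is given by the same product with $\det(y_p-1)$ in place of $\det(y_p-p)$. Finally, $N_p$ acts as $p$ where $\Psi$ is unramified, and as $1$ where it is ramified.
\end{proof}

Let $\msl_D\in\msi[[t]]$ be the integral of $\psi$ against $\mu(\fq D_0\fp^{*\infty})$. Specialise Proposition~\ref{MC} by $\Psi\mapsto\psi$, and write $\mathbf u_D$ for the image of $\mathbf u$. For $p\nmid D$, the rows of $\bM$ at $p$ become $a_p(y_p-p)f(x_p)$. Moreover $\det y_p=p$, so $\det(y_p-p)=p\det(y_p-1)\ne0$. Cancelling the Euler factors gives
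\begin{equation}\label{spec}
\msl_D=\mathbf u_D\,\Theta_D\prod_{p\in S,\ p\nmid D}pa_p^2,
\end{equation}
where $\Theta_D$ is formed like $\Theta$, from $F_D$ and $\psi$.

Now pass to $\CO$, and compare $\bM_q$ with $M_{U_1}(D)$, using the proof of Lemma~\ref{local}. At an odd $p\mid D$, the map $Z_p/\CB_p\to U_1$ has determinant $4$ or $2$, according as $p$ is split or inert in $K$. The place $\infty$ contributes a unit. At $2$, the coboundary and the map $f^+\mapsto f^+(r_2)$ each contribute $2^a$. These comparisons, like \eqref{isog}, are local. So we may choose the basis of each $Z_v/\CB_v$, depending only on $v$, $U$ and $\chi_D|_{\Phi_v}$, in such a way that
\begin{equation}\label{theta}
\Theta_D=\pm2^{m(D)+c}\det M(D),
\end{equation}
where $c=2a$ for odd $D$ and $c=0$ for even $D$.

\begin{proof}[Proof of Theorem~\ref{main1}]
Apply (A) to $\varepsilon=\phi_D$. For odd $D$ we have $G(\varepsilon)=1$, and the two Euler factors above $2$ both equal $1-\phi_D(\fp^*)^{-1}$, which has valuation $a$. For even $D$ they are $1$, and $G(\varepsilon)$ is a unit times $\sqrt d$. So $\ord\msl_D(0)=c+\ord\CL(D)$. The first assertion now follows from \eqref{spec} and \eqref{theta}. The second is Lemma~\ref{inert}.

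At $1+t=5^{k-1}$, the character $\psi$ corresponds to $\phi^k\ov\phi^{\,1-k}\chi_D\chi_{-4}^{k-1}$. By (A), the value of $\msl_D$ there is $D^{1/2-k}L_k(D)$, up to non-zero factors depending only on $k$ and the class. If $D$ is regular and $\Sel(D)=0$, then $\det M(D)$ is a unit of $\Z_2[[\varpi]]$. So none of these values is zero.
\end{proof}

\begin{prop}\label{square}
Suppose that the class contains $D_*$ with $\Sel(D_*)=0$. Then for each $D$ in the class there is $c_D\in\CO$ satisfying \eqref{interp}, for $k=1$ only if the class is anomalous. There are elements $u_I\in\CO$, indexed by the subsets of $S$, such that
\begin{equation}\label{zhao}
c_D^2=\pm u(D)\det M(D),\qquad u(D)=\sum_{I\subset\{p\mid D_0\}}(-2)^{\#I}u_I,
\end{equation}
whenever the primes of $D_0$ lie in $S$. If $\det M(D)\ne0$, then $u(D)$ is a unit.
\end{prop}

\begin{proof}
Write $D/D_*=5^e$ with $e\in\Z_2$, and put
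\[
C_D=2^{m(D_*)-m(D)}\sqrt{D/D_*}\,(1+t)^e\,\msl_D/\msl_{D_*}.
\]
It interpolates the left side of \eqref{interp}. By \eqref{spec} and \eqref{theta}, it is $\det M(D)$ times a unit of $\CO\hat\otimes\msi$. Its interpolated values lie in $\Q_2$ by (D), so $C_D\in\CO$.

Up to sign and a constant, the unit is $\mathbf u_D\prod_{p\mid D_0}\beta_p$, where $\beta_p\equiv1\bmod2$ depends only on $p$. Let $\sigma_p\in\Delta$ be the inertia generator at $p$. Expand $\mathbf u$ in the basis $\prod_{p\in I}(\sigma_p-1)$, and multiply out. This gives an expansion of the shape \eqref{zhao}, with coefficients in $\CO\hat\otimes\msi$. Applying a continuous $\Z_2$-linear retraction $\msi\to\Z_2$ gives coefficients in $\CO$. It does not change the unit when $\det M(D)\ne0$.

It remains to show that $C_D$ is a square. In the anomalous case this is (D). Let the class be regular, with $C_D\ne0$, and let $\fa\not\ni2$ be a prime of height one of $\Z_2[[t]]$. The character $\psi^*$ is non-trivial on $\Phi_2$ modulo $\fa$. Otherwise inertia would show that $1+t$ is a root of unity, and Frobenius that $\phi(\fp^*)$ is one.

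So the constructions of Section~\ref{S2}, with $f_0=\partial(0,1)$, give Lagrangians $\CA,\CB$ in a perfect quadratic module over $\Z_2[[t]]_\fa$. The valuation of $\Theta_D$ at $\fa$ is the length of $\CH/(\CA+\CB)$. This length is even, since projection onto $\CA$ along $\CB$ defines a perfect alternating pairing on the quotient, as in \eqref{proj}. The same holds for $D_*$.

By Weierstrass preparation, $C_D=\beta(1+t)^i(1+t^2g_1)g_2^2$, with $\beta\in\Q_2^\times$, $i\in\Z_2$, $g_1\in\Z_2[[t]]$ and $g_2\in\Q_2(t)$. The factor $1+t^2g_1=1+4\varpi^2g_1$ is a square in $\CO$. By (D), $\beta5^{i(k-1)}$ is a square in $\Q_2$ for all large $k$. So $\beta$ is a square and $i$ is even. As $\CO$ is normal, $C_D$ is a square in $\CO$.
\end{proof}

\section{Milnor invariants and the distribution of central $L$-values}\label{S6}

Fix a box. Let $F$ act on $U\otimes\Z_2[\Delta]$, with $x_p$ acting as $\sigma_p$ for $p\in S$, and with $x_2,x_q,x_\infty$ acting as they do on $U$. This action is the same for all $D$ in the box. Expand the image of a Fox derivative $\partial\theta(y)/\partial x$ in the basis $\prod_{p\in I}(\sigma_p-1)$. The $(y,x)$ block of $J(D)$ is then
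\begin{equation}\label{J}
\sum_{I\subset\{p\mid D_0\}}(-2)^{\#I}J_{y,x,I},
\end{equation}
where $J_{y,x,I}\in\mathrm{End}(U)$ does not depend on $D$. We say that it \emph{involves} the primes in $I$, and those primes of $S$ which index $y$ or $x$.

For $0\le j<N$, the \emph{lower data} of $D$ at level $j$ are the following, listed by position and taken modulo $(2^{N+3},\varpi^{2N})$.
\begin{itemize}
\item For each $p\mid D_0$ and each of the two possible values of $\chi_D(y_p)$: the maps $f\mapsto f(r_p)$ and $[\,,](r_p)$, the module $\CB_p$, and the basis of $Z_p/\CB_p$.
\item The $J_{y,x,I}$ which involve at most $j+1$ primes of $D_0$.
\item The $u_I$ with $\#I\le j+1$, once $D_*$ is known to exist.
\end{itemize}
Each item is a function of at most $j+1$ primes. The \emph{top data} are the $J_{y_p,x_l,I}\bmod2$ with $\#I=j$ which involve $j+2$ distinct primes of $D_0$. They lie in $\F_2[\sigma]$. All the data together take $\exp(O(\ell^{j+2}))$ values.

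Take distinct $l_0,\dots,l_j\in\CI_1$ and $p\in\CI_2$. The associated \emph{shift} changes only top data which involve exactly these positions. It adds $1+\sigma$ to the entries $(y_p,x_l)$ and $(y_l,x_p)$, for $l=l_0$ and, if $j\ge1$, also for $l=l_1$.

\begin{prop}\label{shift}
The decomposition groups can be chosen so that, in every box and at every level $j<N$, each shift changes the law of the data by $O(\exp(-(\log X)^{0.05}))$ in total variation.
\end{prop}

We need two lemmas. Consider the $\F_2$-algebra on non-commuting letters $X_p,X_p^\sigma$, for $p\in S$, modulo the words in which a prime is repeated. Adjoin $\sigma$, acting on the letters by conjugation. Define a homomorphism $\Mag$ from $F$ to the units by sending $x_p$ to $1+X_p$ for $p\in S$, and $x_2,x_q,x_\infty$ to their images in $\Gal(E/\Q)$. Write $\Mag(g)=\sum_{\mathsf w}(g|\mathsf w)\,\mathsf w\cdot g|_E$, where $\mathsf w$ runs over the words. We apply this to $\Phi$ through $\theta$.

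Let $p$ split in $E$. Apply $\Mag$ to the identity $y_p-1=\sum_x(\partial y_p/\partial x)(x-1)$, and reduce modulo the left ideal generated by $\sigma-1$. For $l\notin I$ we obtain
\begin{equation}\label{JM}
J_{y_p,x_l,I}\equiv\sum_{\mathsf w}\bigl((y_p|\mathsf wX_l)+(y_p|\mathsf wX_l^\sigma)\,\sigma\bigr)\bmod2,
\end{equation}
where $\mathsf w$ runs over the words whose set of primes is $I$.

Let $F^\flat$ and $G^\flat$ be the quotients of $F$ and $G$ by the $x_p$ with $\log p>(\log X)^{0.2}$. The map $F^\flat\to G^\flat$ does not depend on the decomposition groups at these $p$. Fix the other decomposition groups.

\begin{lem}\label{cheb}
For the primes $p$ in high cells, there are $\tilde y_p\in F^\flat$, mapping to Frobenius elements at $p$, with the following property. Let $Q$ be a set of at most $2N$ primes from low cells, whose product is not divisible by $e_X$. Let $\varphi:F^\flat\to\{\pm1\}$ factor through $\Mag$, with the letters outside $Q$ set to zero. Suppose that $\varphi(gy)=-\varphi(y)$ for all $y$, for some $g\in[F^\flat,F^\flat]$. Then the mean of $\varphi(\tilde y_p)$ over any high cell is $O(\exp(-(\log X)^{0.3}))$.
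\end{lem}

\begin{proof}
Choose the $\tilde y_p$ independently at random. To do so, take a Haar random conjugate of Frobenius in $G^\flat$, and then a Haar random lift. The expectation of $\varphi(\tilde y_p)$ is a class function of the Frobenius of $p$ in a Galois extension $L/\Q$. This extension has bounded degree, and is unramified outside $2q\infty$ and $Q$. Adjoin $\mu_{8q}$ to it. Then $\log|d_L|\ll(\log X)^{0.2}$.

Since $g$ lies in the commutator subgroup, the class function has mean zero on each coset of $\Gal(L/\Q(\mu_{8q}))$. The Chebotarev theorem of \cite[Theorem~1.3]{LO} applies for $\log x\gg(\log|d_L|)^2$, with error $O(x^{\beta}+xe^{-c\sqrt{\log x}})$. The possible exceptional zero $\beta$ comes from a quadratic subfield \cite[Theorem~3]{St}. So $\beta\le1-c(\log X)^{-1/4}$, by the condition on $Q$. Hence the expected mean over a high cell satisfies the stated bound.

By Chebyshev's inequality, the mean over a cell of size $n'$ differs from its expectation by more than $n'^{-1/4}$ with probability at most $n'^{-1/2}$. Here $\log n'\gg(\log X)^{0.7}$. There are only $\exp(O((\log X)^{0.2}))$ choices of $E$, $Q$, $\varphi$ and the cell. So some choice of the $\tilde y_p$ works for all of them.
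\end{proof}

Choose the decomposition groups at these primes so that $y_p$ and $\tilde y_p$ agree in $G^\flat$. Only then choose $\theta$ by Proposition~\ref{heeg}.

Fix the positions $l_0,\dots,l_j,p$ of a shift, and regard these primes as variables. An $\F_2$-valued function of them is \emph{simple} if it is a function of boundedly many $\F_2$-valued functions, each of which omits a variable. A word is \emph{full} if its primes are exactly these variables. For a full word ending in $X_v$, define the Milnor invariant $\mu(\mathsf wX_v)=(y_v|\mathsf w)$. Extend this to all full words by $\mu(\mathsf w^\sigma)=\mu(\mathsf w)$.

\begin{lem}\label{recip}
Modulo simple functions, $\mu$ is invariant under cyclic rotation of a full word, and $\mu(\mathsf wX_p)=(\tilde y_p|\mathsf w)$.
\end{lem}

\begin{proof}
Set the letters of all other primes to zero. This kills their relations $r_v$. For a variable $v$, which splits in $E$, we have
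\begin{equation}\label{magr}
\Mag(r_v)=1+\Mag(y_v)X_v\Mag(y_v)^{-1}+X_v.
\end{equation}
Every non-empty word occurring here contains $v$ and has length at least $2$.

Let $\mathsf w$ be full, and take the sum of the coefficients of $\mathsf w$ and $\mathsf w^\sigma$ in $\prod\Mag(r_v)=1$. Terms which draw on two factors are simple. So $\sum_v\bigl((r_v|\mathsf w)+(r_v|\mathsf w^\sigma)\bigr)$ is simple.

Let $v\in\{\infty,2,q\}$. After we identify each full word with its $\sigma$-conjugate, the elements $1+(\text{sum of full words})$ form a central subgroup of exponent $2$. Since $r_v$ lies in the Frattini subgroup of $\Phi_v$, its term depends only on the coefficients of shorter words in the generators of $\Phi_v$. So it is simple.

For a variable $v$, \eqref{magr} shows that the term is simple unless $v$ is the last or the first prime of $\mathsf w$. In the first case it is $\mu(\mathsf w)$. In the second it is, modulo simple functions, $\mu$ of the word obtained by moving the first letter to the end. This proves the first assertion.

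In $F^\flat$ we have $\theta(y_p)=\eta_p\tilde y_p$, with $\eta_p$ in the image of $R$. So $\Mag(\eta_p)-1$ lies in the ideal generated by the $\Mag(r_v)-1$ and their $\sigma$-conjugates. For each $p$, fix an expression for it as a sum of terms $\mathsf w_1(\Mag(r_v)-1)\mathsf w_2$ and their conjugates, using all the letters of $F^\flat$.

Then $(\eta_p|\mathsf w)$ is a bounded sum of products, over the factorisations $\mathsf w=\mathsf w_1\mathsf w'\mathsf w_2$ with $\mathsf w'$ non-empty, and over $v$ in $\{\infty,2,q\}$ or in $\mathsf w'$. In each product, one factor is a coefficient of $\Mag(r_v)$, and omits $p$. The other depends only on $p,v,\mathsf w_1,\mathsf w_2$, and omits a prime of $\mathsf w'$ by the remark after \eqref{magr}. So $(\eta_p|\mathsf w)$ is simple. The cross terms in $\Mag(\eta_p)\Mag(\tilde y_p)$ are simple too.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{shift}]
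Let $\Upsilon$ be a linear form on the top data which takes the value $1$ on the shift. By Fourier inversion, it suffices to bound by $O(\exp(-(\log X)^{0.06}))$ the mean of $(-1)^\Upsilon$ times the indicator of a value of the lower data.

Fix all primes except $l_0,\dots,l_j,p$. Each lower datum omits one of these variables. So does each top datum, except those which involve exactly the variables. By \eqref{JM}, the latter are linear in $\mu$.

For $y\in F^\flat$, let $\mu_y$ be the function on full words which is invariant under rotation and under $\sigma$, and satisfies $\mu_y(\mathsf wX_p)=(y|\mathsf w)$. Let $\mathrm{Top}(y)$ be the top data formed from $\mu_y$ by \eqref{JM}, the remaining entries being zero. Put $\varphi(y;l_0,\dots,l_j)=(-1)^{\Upsilon(\mathrm{Top}(y))}$. By Lemma~\ref{recip}, it suffices to bound the mean of $\varphi(\tilde y_p;l_0,\dots,l_j)$ times a product of functions bounded by $1$, each omitting a variable.

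Apply the Cauchy--Schwarz inequality once in each variable. The $2^{j+2}$-th power of the absolute value of this mean is at most
\begin{equation}\label{CS}
\mathop{\mathbb E}_{l_i^0,\,l_i^1}\ \Bigl|\mathop{\mathbb E}_p\prod_{e\in\{0,1\}^{j+1}}\varphi(\tilde y_p;l_0^{e_0},\dots,l_j^{e_j})\Bigr|^2.
\end{equation}

Now consider the commutator $g=[x_q,[x_{l_j},\dots[x_{l_1},x_{l_0}]\dots]]$. We have $\Mag(g)=1+\Pi+\Pi^\sigma$, where $\Pi=[X_{l_j},\dots[X_{l_1},X_{l_0}]\dots]$. So $\mathrm{Top}(gy)=\mathrm{Top}(y)+\mathrm{Top}(g)$.

We claim that $\mathrm{Top}(g)$ is the shift. The function $\mu_g$ is supported, up to rotation and $\sigma$, on the words of $\Pi X_p$ and of $\Pi X_p^\sigma$. The entry $(y_v,x_l)$ counts the cyclic words in which $l$ immediately precedes $v$. It gives weight $1$ to those in which the two letters carry the same exponent, and weight $\sigma$ to the others. If neither $v$ nor $l$ is $p$, the two families cancel. Otherwise the entry is $1+\sigma$ times the number of words of $\Pi$ which end, or begin, with the other prime. This number is $1$ for $l_0$, and $2^{i-1}$ for $l_i$ with $i\ge1$. The claim follows.

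Thus $\varphi(gy)=-\varphi(y)$. Suppose that the primes $l_i^0,l_i^1$ in \eqref{CS} are distinct, and form $g$ from the $l_i^0$. Multiplication by $g$ changes the sign of the factor $e=0$. It fixes the other factors, since $\Mag(g)$ becomes $1$ when any of its primes is suppressed. So Lemma~\ref{cheb} bounds the inner mean, unless $e_X$ divides the product of these primes. The excluded tuples have proportion $O(\exp(-(\log X)^{0.09}))$. This proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
We first check that $\mu_\CO$ exists. Condition a Haar random alternating matrix of size $2g$ to have corank $2i<2g$ modulo $\fm$. By the Schur complement, its Pfaffian is a Haar random unit times the Pfaffian of an independent random alternating $2i\times2i$ matrix with entries in $\fm$. The probabilities of the coranks converge to a probability distribution as $g\to\infty$ \cite[Case~2.13]{Sm2}. So the laws converge.

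Fix a box and a level $j<N$. Let $D$ be uniform in the box. Let $\gamma$ be an independent uniform element of the group generated by the $O(\ell^{j+2})$ shifts. By Proposition~\ref{shift}, we can couple these with a uniform $D'$ in the box so that, with probability $1-o(1)$, the data of $D'$ are those of $D$ shifted by $\gamma$. By Proposition~\ref{generic}, we may suppose that both are generic.

We verify the hypotheses of Proposition~\ref{vary}. The block $J_{y_p,x_v,\emptyset}$ acts on $U/U'$ by $\zeta_v(y_p)$, and $1+\sigma$ acts there by zero. So the signs $\chi_D(y_p)$ agree for $D$ and $D'$. By \eqref{b} and the lower data, so do $b$, $\CB$ and the bases, to the required precision. The conditions on $\delta$ follow from \eqref{J}, since $(1+\sigma)f(x_l)=\tau_l(f)\epsilon$ in $\ov U$.

By Proposition~\ref{vary} and Lemma~\ref{span}, $\CM(D')$ is congruent modulo $(2^{j+1},\varpi^N)$ to $\CM(D)+2^jZ$, where $Z$ is a uniform alternating matrix independent of $D$. So, up to $o(1)$, the law of $\CM$ modulo $(2^{j+1},\varpi^N)$ is the uniform lift of its law modulo $(2^j,\varpi^N)$. By induction on $j$, the matrix $\CM(D)$ is asymptotically uniform modulo $(2^N,\varpi^N)$.

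Its size $w$ is even and tends to infinity, and $N$ is arbitrary. By \eqref{fact}, $\det M(D)$ is a unit for a positive proportion of $D$, so $D_*$ exists. Also $\det M(D)\ne0$ with probability $1-o(1)$ in each box. For such generic $D$, Proposition~\ref{square} and \eqref{fact} give
\[
c_D^2=\varsigma(D)^2\det\CM(D),\qquad\varsigma(D)^2=\pm u(D)\nu(D).
\]
Here $\varsigma(D)$ is a unit, which we normalise by $\varsigma(D)\equiv1\bmod(4,\varpi)$.

Repeat the coupling, now with the $u_I$ among the lower data. By \eqref{zhao}, we have $u(D')\equiv u(D)\bmod(2^{j+2},\varpi^{2N})$. By Proposition~\ref{vary}, $\varsigma(D')^2\equiv\varsigma(D)^2\bmod(2,\varpi^{2N})$. Hence $\varsigma(D')\equiv\varsigma(D)\bmod(2,\varpi^N)$.

If $j\ge1$, the two signs $\pm$ agree, as one sees modulo $(4,\varpi)$. So the squares are congruent modulo $(2^{j+2},\varpi^N)$. In $\CO/\varpi^N$, the sum $\varsigma(D')+\varsigma(D)$ is twice a unit. Therefore, for every $j$,
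\[
\varsigma(D')\equiv\varsigma(D)\bmod(2^{j+1},\varpi^N).
\]

Let $\CM^\natural(D)$ be $\CM(D)$ with its first row and first column multiplied by $\varsigma(D)$. The last congruence shows that the induction above applies equally to $\CM^\natural$. So $\CM^\natural(D)$ is asymptotically uniform modulo $(2^N,\varpi^N)$, and $c_D^2=\det\CM^\natural(D)$. Summing over the boxes shows that $c_D^2$ is equidistributed for $\mu_\CO$. This proves (1), and (2) for the anomalous classes. For the regular classes, (2) follows from (1) on setting $z=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Consider a Haar random alternating matrix of size $2g$ over a complete discrete valuation ring with residue field $\F_2$. The entries of its first row have least valuation $i$ with probability $(1-2^{1-2g})2^{(1-2g)i}$. After a change of basis, that row has a single non-zero entry. The Pfaffian is then this entry times the Pfaffian of an independent Haar random matrix of size $2g-2$. So the valuation of the Pfaffian equals $j$ with limiting probability $\alpha_j$, and $\sum\alpha_j=1$.

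Apply this to $\Z_2$. Since $\ord\CL(D_*)=m(D_*)$, Theorem~\ref{main2}(2) gives the densities in (1), and shows that $\CL(D)\ne0$ for almost all $D\in\fD$. The set $\fD$ has density $3q/(\pi^2(q+1))$. If $q$ divides a positive fundamental discriminant $D$, then $A^{(D)}=A^{(-D/q)}$, whose Hecke character has root number $-1$. This proves (1).

For (2), apply the same computation to $\Z_2[[z]]/2=\F_2[[z]]$, and use Theorem~\ref{main2}(1) with the Weierstrass preparation theorem. When $c_D$ is a unit, \eqref{interp} shows that no $L_k(D)$ vanishes.
\end{proof}

\end{document}
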